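\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:} }
\newcommand{\bsq}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf Integral tests for the most visited sets\\ of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the position of the most visited translate of a finite set for an irreducible random walk in $Z^d$. For $d\ge2$ we prove an integral test for its rate of escape from the origin, valid for all transient walks and all planar walks with finite variance. In particular, the favorite site of the planar simple random walk comes within distance $\sqrt n\,(\log n)^{-1/2}(\log\log n)^{-\gamma}$ of the origin infinitely often if and only if $\gamma\le1$. For the simple random walk in every dimension $d\ge1$, we also prove an integral test for the upper functions of the favorite site.
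\end{abstract}

\section{Introduction}

Let $X_n$, $n=0,1,\ldots$, be a random walk in $Z^d$ started at the origin. Throughout, the walk is irreducible, meaning that every site can be reached with positive probability. For $E\subseteq Z^d$ write
\[
\mu_n(E)=\sum_{i=0}^n\one_E(X_i).
\]
Fix a finite nonempty set $A\subset Z^d$ and put $M_n=\max_x\mu_n(x+A)$. A translate $x+A$ that attains this maximum is called {\em most visited} at time $n$, and $K_n$ denotes the union of all such translates. When $A=\{0\}$, $K_n$ is the set of favorite sites of Erd\H os and R\'ev\'esz \cite{ER}.

For symmetric transient walks with finite variance, Cs\'aki, F\"oldes, R\'ev\'esz, Rosen and Shi \cite{CFRRS} found the limit of $M_n/\log n$, extending a theorem of Erd\H os and Taylor \cite{ET}. For the planar simple random walk and $A=\{0\}$, Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that $M_n\sim\pi^{-1}(\log n)^2$. Our subject is the position of $K_n$. Let $B(r)=\{x\in Z^d:|x|\le r\}$ and
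\[
U_n(r)=\E\,\mu_n(B(r)).
\]

\begin{theorem}\label{t1}
Let $d\ge2$. Suppose that $X$ is transient, or that $d=2$ and $X$ has mean zero and finite variance. Let $r_n\ge1$ be nondecreasing, and assume that $p_n=U_n(r_n)/n$ satisfies $\sup_{m\le n}p_n/p_m<\infty$. If
\begin{equation}\label{test}
\sum_n\frac{U_n(r_n)}{n^2}
\end{equation}
converges, then a.s.\ $K_n\cap B(r_n)=\emptyset$ for all large $n$. If it diverges, then a.s.\ $K_n\subseteq B(r_n)$ for infinitely many $n$.
\end{theorem}

No symmetry is assumed, and no moments are needed in the transient case. For centered walks the test is explicit. Let $V_n=\min\{|x|:x\in K_n\}$.

\begin{theorem}\label{t2}
Let $d\ge2$ and let $X$ have mean zero and finite variance. Let $\psi_n\le1$ be nonincreasing, with $\psi_n\sqrt n\ge1$ nondecreasing. Then $\PP(V_n\le\psi_n\sqrt n\mbox{ i.o.})$ equals $0$ or $1$ according as the series
\begin{equation}
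\sum_n\frac{\psi_n^2\log(e/\psi_n)}{n}\quad(d=2),\qquad\qquad\sum_n\frac{\psi_n^2}{n}\quad(d\ge3)
\end{equation}
converges or diverges.
\end{theorem}

\begin{corollary}\label{cor}
For the simple random walk in $Z^2$, almost surely,
\[
\liminf_{n\to\infty}\frac{(\log n)^{1/2}(\log\log n)^\gamma}{\sqrt n}\,V_n=
\begin{cases}0&\mbox{if }\gamma\le1,\\ \infty&\mbox{if }\gamma>1.\end{cases}
\]
In $Z^d$, $d\ge3$, the same holds with the threshold $1$ replaced by $1/2$.
\end{corollary}

On the line, Bass and Griffin \cite{BG} discovered that the favorite sites escape to infinity, and the rate was studied further by Lifshits and Shi \cite{LS} and Bass \cite{Bass}. In the plane it was known from \cite{DPRZ} that $\log V_n/\log n\to1/2$. Hao, Li, Okada and Zheng \cite[Section 1]{HLOZ} list the planar rate of escape as an open problem. Theorem \ref{t2} solves it.

We next ask how far from the origin a favorite site can be.

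\begin{theorem}\label{t3}
Let $X$ be the simple random walk in $Z^d$, $d\ge1$, and let $A=\{0\}$. Let $\lambda_n\ge1$ be nondecreasing and put $a_n=\lambda_n\sqrt{n/d}$. If
\begin{equation}\label{test2}
\sum_n\frac{\lambda_n^{d-2}}{n}\,e^{-\lambda_n^2/2}
\end{equation}
converges, then a.s.\ $K_n\subseteq B(a_n)$ for all large $n$. If it diverges, then a.s.\ $K_n\cap B(a_n)=\emptyset$ for infinitely many $n$.
\end{theorem}

The classical test for $|X_n|$ itself has $\lambda_n^d$ in place of $\lambda_n^{d-2}$, see \cite{DE}. Thus the boundary $\lambda_n^2=2\log\log n+\alpha\log\log\log n$ is crossed infinitely often by the walk when $\alpha\le d+2$, but by the favorite site only when $\alpha\le d$. For $d=1$ the problem goes back to \cite{ER}. It was known that the favorite site obeys the law of the iterated logarithm \cite{ER,BG} but not Kolmogorov's test; see \cite{CS} and the survey \cite{ST}.

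The proofs need no precise information on $M_n$. Reversing time turns the probability that the starting point is a favorite into an increment of $\E M_n$, and these increments telescope over scales. Time reversal is used here as Dvoretzky and Erd\H os \cite{DE} used it for the range. Controlling increments on average over scales is an idea from \cite{DH} and \cite{BDZ}. We also use cyclic rotation of the steps, as in \cite{Sp56}, and the insertion of short loops, which was applied to favorite sites in \cite{HLOZ}.

The main estimate, the Localization Lemma \ref{loc}, is in Section \ref{s2}. Section \ref{s3} contains the proof of Theorem \ref{t1}, Section \ref{s4} those of Theorem \ref{t2} and Corollary \ref{cor}, and Section \ref{s5} that of Theorem \ref{t3}. The constants $c,C$ may change from line to line. They may depend on the walk, on $A$ and on the given sequences.

\section{Localization for the most visited sets}\label{s2}

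For $s\le t$ let $\mu_{s,t}(E)=\sum_{i=s}^t\one_E(X_i)$. Define $M_{s,t}$, $K_{s,t}$ and the phrase ``most visited in $[s,t]$'' using $\mu_{s,t}$ in place of $\mu_n$. The following observation is used repeatedly.

\begin{itemize}
\item[(R)] If a translate is most visited in $[s,t]$, and its visits during $[s,t]$ all fall in a subinterval $[s',t']$, then it is most visited in $[s',t']$. If it is the only such translate for $[s,t]$, it is the only one for $[s',t']$.
\end{itemize}

Let $\rho$ be the diameter of $A$, $T_y=\min\{i\ge0:X_i=y\}$ and $g_n=\E\mu_n(\{0\})$. Under the hypotheses of Theorem \ref{t1}, either $g_n\asymp1$ or $g_n\asymp\log n$. The Markov property at $T_y$ gives
\begin{equation}\label{hit}
\sum_{y\in E}\PP(T_y\le n)\le \E\mu_{2n}(E)/g_n.
\end{equation}
From any starting point, a set of diameter at most $r$ is visited at most $U_n(r)$ times on average in $n$ steps. By covering,
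\begin{equation}\label{dbl}
\sup_z\E\mu_{kn}\big(z+B(kr+k)\big)\le C_kU_n(r).
\end{equation}
Markov's inequality and the strong Markov property give $\PP(\mu_n(\{0\})>k\lceil2g_n\rceil)\le2^{-k}$. A union bound over the times of first visits then yields
\begin{equation}\label{crude}
\PP(M_n>Cg_n\log n)\le n^{-d-4},\qquad n\ge2.
\end{equation}

The first lemma is a device for breaking ties.

\begin{lemma}\label{tie}
For any $a,a'\in A$ there is a path of positive probability from $a'$ to $a$ whose occupation measure $\nu$, with the initial point not counted, satisfies $\nu(A)\ge\nu(x+A)+2$ for all $x\ne0$.
\end{lemma}

\pf{Lemma \ref{tie}}
Take a closed path $z_0,z_1,\ldots,z_l=z_0$ of positive probability. For $b\in A$ and $1\le i\le l$, start this cycle at $z_i$ and translate it so that it starts at $b$. The total occupation measure $\nu_0$ of these $l|A|$ loops satisfies
\[
\nu_0(x+A)=\sum_yf(y)f(y-x),\qquad f(y)=\#\{(b,i):b+z_i=y\}.
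\]
Since $f$ has finite support, this has a strict maximum at $x=0$. Now take a path from $a'$ to $a$ through all points of $A$, and insert each of the loops a large number of times. \bsq

Put $q_k=\PP(0\in K_k)$ and $\hat q_k=\PP(X_k\in K_k)$. Let $q'_k$ be the probability that $0$ and $X_k$ lie in one translate that is most visited at time $k$.

\begin{lemma}\label{qq}
For any irreducible walk there is an integer $p$ such that, for $k\ge2$,
\begin{align}
q_k+\hat q_k&\le C(\E M_{k+p}-\E M_k),\label{q1}\\
q'_k&\le\frac{Cg_k\log k}{k}\sum_{l=k}^{k+p}\PP(X_l=0)+Ck^{-d-3}.\label{q2}
\end{align}
Under the hypotheses of Theorem \ref{t1} there are numbers $b_j\ge1$, $j\ge3$, with $\sum_{j\le J}b_j\le CJ$ for all $J$, such that for $N=2^j$,
\begin{equation}\label{qs}
\sum_{k=N/4}^{8N}(q_k+\hat q_k)\le b_jg_N,\qquad\sum_{k=N/4}^{8N}q'_k\le b_j\frac{g_N^2}{N}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{qq}}
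Choose $p$ with $\PP(X_p=0)>0$, larger than the lengths of the paths in Lemma \ref{tie}. If $X_k\in K_k$ and $X_{k+p}=X_k$, then $M_{k+p}>M_k$. This bounds $\hat q_k$. The reversed path $X_{k-i}-X_k$, $0\le i\le k$, has the law of $-X$ and the same $M_k$ as the original one. So $q_k$ is the quantity $\hat q_k$ for the walk $-X$, which has the same $\E M_n$. This proves (\ref{q1}).

Suppose that $x+A$ is most visited at time $k$, with $0=x+a$ and $X_k=x+a'$. Append the path of Lemma \ref{tie}, translated by $x$. For fixed $(a,a')$ this operation is injective and changes probabilities by a constant factor. It produces a closed path of length $l\le k+p$ which, over the times $1,\ldots,l$, has a unique most visited translate, and this translate contains the starting point. At most $M_l$ of the $l$ cyclic rotations of a closed path have this property, and rotations preserve probabilities. Hence
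\[
q'_k\le C\sum_{l=k}^{k+p}l^{-1}\E(M_l;X_l=0),
\]
and (\ref{q2}) follows from (\ref{crude}).

Summing over $k$, we see that (\ref{qs}) holds with
\[
b_j=C\Big(1+\frac{\E M_{16N}-\E M_{N/4}}{g_N}+j\,\frac{g_{16N}-g_{N/4}}{g_N}\Big).
\]
For $J/2<j\le J$ we have $g_{2^j}\asymp g_{2^J}$. By telescoping and (\ref{crude}), $\sum_{J/2<j\le J}b_j\le CJ$. Adding these bounds for $J,J/2,\ldots$ completes the proof. \bsq

Summation by parts shows that any nonnegative sequence with $\sum_{j\le J}b_j\le CJ$ for all $J$ also satisfies
\begin{equation}\label{abel}
\sum_{j\le J}b_jw_j\le C\sum_{j\le J}w_j\qquad\mbox{whenever $w_j\ge0$ is nonincreasing.}
\end{equation}

We need one more observation. Since $\E\mu_h(\{0\})^2\le2g_h^2$, the Paley--Zygmund inequality gives $\PP(\mu_h(\{0\})\ge g_h/2)\ge1/8$. Also, $M$ increases by at most one per step, and $X_t\in K_t$ whenever it increases at time $t$. Therefore:

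\begin{itemize}
\item[(I)] Let $X$ have mean zero and finite variance, and let $\theta$ be a stopping time with $X_\theta\in K_\theta$. With conditional probability at least $1/16$, the walk stays within $C\sqrt h$ of $X_\theta$ during $[\theta,\theta+h]$, and $X_t\in K_t$ for at least $g_h/2$ times $t$ in this interval.
\end{itemize}

\begin{lemma}[The Localization Lemma]\label{loc}
Under the hypotheses of Theorem \ref{t1}, for $N=2^j$, $r\ge0$ and $z\in Z^d$,
\begin{equation}\label{locb}
\PP\big(K_n\cap(z+B(r))\ne\emptyset\mbox{ for some }n\in[2N,4N]\big)\le Cb_j\frac{U_N(r)+N^{3/4}}{N}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{loc}}
We first show that for any ball $F=z+B(r')$,
\begin{equation}\label{I}
I(F):=\sum_{t=N}^{5N}\PP(X_t\in K_t\cap F)\le Cb_jg_N\frac{U_N(r')}{N}.
\end{equation}
Suppose that $X_t\in F$ lies in a translate that is most visited at time $t$. If this translate is not visited before time $N/2$, then by (R), $X_t\in K_{s,t}$ for every $1\le s\le N/2$. Average over $s$ and use the independence of $X_s$ from the later steps. The contribution of this case to $I(F)$ is at most
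\[
\frac2N\sum_{k=N/2}^{5N}\hat q_k\,\sup_w\E\mu_N(F-w).
\]
Otherwise the translate is first visited at a time $m<N/2$, at a site $y\in F+B(\rho)$ with $T_y=m$. By (R), $X_m$ and $X_t$ lie in one translate that is most visited in $[m,t]$. This case contributes at most
\[
\sum_{y\in F+B(\rho)}\PP(T_y\le N)\sum_{k=N/2}^{5N}q'_k.
\]
Now (\ref{I}) follows from (\ref{hit}), (\ref{dbl}) and (\ref{qs}).

On the event in (\ref{locb}), some translate contained in $E=z+B(r+\rho)$ is most visited at a time $n\in[2N,4N]$. Consider the last visit to it up to time $n$.

If this visit is before time $N$, let $m$ be the time of the first visit. By (R), $X_m\in K_{m,t}$ for all $t\in(3N/2,2N]$. Averaging over $t$, the probability of this case is at most
\[
\sum_{y\in E}\PP(T_y\le N)\,\frac2N\sum_{k=N/2}^{2N}q_k\le Cb_j\frac{U_N(r)}N.
\]

Otherwise, by (R), $X_t\in K_t\cap E$ for some $t\in[N,4N]$. In the transient case this has probability at most $I(E)$, and $g_N\le C$. In the planar case apply (I) at the first such time, with $h=\lfloor\sqrt N\rfloor$, so that $g_h\ge cg_N$. The probability is then at most $Cg_N^{-1}I(z+B(r+CN^{1/4}))$. Since
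\[
U_N(r+CN^{1/4})\le CU_N(r)+CN^{1/2}g_N,
\]
(\ref{I}) gives the result in both cases. \bsq

\section{Proof of Theorem \ref{t1}}\label{s3}

Let $w_j=\sup_{i\ge j}p_{2^i}$ and $W_J=\sum_{j\le J}w_j$. Then $w_j$ is nonincreasing and $w_j\asymp p_{2^j}$, so (\ref{test}) converges if and only if $W_J$ is bounded. By Lemma \ref{loc} and (\ref{abel}),
\begin{equation}\label{sum}
\sum_{j\le J}\sup_z\PP\big(K_n\cap(z+B(r_{2^{j+3}}))\ne\emptyset\mbox{ for some }n\in[2^{j+1},2^{j+3}]\big)\le C(1+W_J).
\end{equation}
The convergence half follows by Borel--Cantelli.

Lemma \ref{loc} with $r$ fixed also shows that a.s.\ $K_n$ eventually avoids any given finite set. A permutation of finitely many steps changes the occupation measure on a finite set only. Hence a.s.\ it leaves $K_n$ unchanged for large $n$. By the Hewitt--Savage law, it is enough in the divergent case to show that $K_n\subseteq B(r_n)$ infinitely often with positive probability.

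The plan is to take a typical path and discard an initial piece, cutting at a time when the walk is close to the set that will later be most visited. We make three preparations.

\medskip\noindent{\bf Step 1: an early and unique maximizer.}
The variables $M_{0,n'}$ and $M_{n',2n'}$ are i.i.d., so $M_{0,n'}\ge M_{n',2n'}$ with probability at least $1/2$. On this event, some translate that is most visited at time $2n'$ is visited by time $n'$. Indeed, otherwise $M_{2n'}=M_{n',2n'}\le M_{0,n'}$, and a maximizer for $[0,n']$ would be such a translate.

At the first visit to this translate insert the loop of Lemma \ref{tie} with $a=a'$. By repeating these loops we may assume that they have a common length $p'$. The translate becomes the unique most visited one, so the insertion can be undone. Thus there is $c_0>0$ such that, for every $n=2n'+p'$,
\begin{equation}\label{early}
\PP(\mbox{one translate is most visited at time $n$, and it is visited by time }n/2)\ge c_0,
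\end{equation}
where ``one'' means exactly one. Let ${\cal N}$ be the set of these $n$ with $N\le n'<3N/2$. For large $N=2^j$, it has $N/2$ elements and lies in $[2N,4N]$.

\medskip\noindent{\bf Step 2: the past spends enough time nearby.}
Let $U_N(r)\ge N^{3/4}$, fix $\delta>0$, and put $h=\lfloor\delta U_N(r)\rfloor$. For large $N$ we have $h\ge\sqrt N$, so $g_h\ge cg_N$. Call a time $m$ {\em isolated} if $T_{X_m}=m$ and $\mu_m(X_m+B(r))\le h$.

Partition $Z^d$ into cubes $Q$ with $\lfloor r/\sqrt d\rfloor+1$ sites per side. An isolated time $m$ with $X_m\in Q$ is one of the first $h$ visits to $Q$. So the visits to $X_m$ during $[m,m+h]$ are among the first $2h$ visits to $Q$. Their conditional mean number is $g_h$, and distinct isolated times have distinct sites. Hence
\[
g_h\,\E\#\{m\le2N:m\mbox{ isolated},\ X_m\in Q\}\le2h\,\PP(\mu_{2N}(Q)>0).
\]
By the Markov property at the first visit to $Q$,
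\[
U_N(r)\sum_Q\PP(\mu_{2N}(Q)>0)\le\sum_Q\E\mu_{3N}(Q+B(r))\le CN.
\]
The expected number of isolated $m\le2N$ is therefore at most $C\delta N/g_N$. Whether $m$ is isolated is independent of the steps after $m$, so (\ref{qs}) gives
\begin{equation}\label{iso}
\sum_{n\in{\cal N}}\PP(X_m\in K_{m,n}\mbox{ for some isolated }m\le n/2)\le C\delta b_jN.
\end{equation}

\medskip\noindent{\bf Step 3: old translates are rarely most visited.}
For $s<n$ put
\[
O_{s,n}=\sum_{t:\,t-s\ge2(n-s)}\frac{\one\{\mbox{some translate most visited in $[s,t]$ is visited in }[s,n]\}}{t-s},
\]
and $O_n=O_{0,n}$. Let $s\le n/2$ and $t\ge2n$. If no translate most visited in $[0,t]$ is visited by time $n$, then $M_{s,t}=M_t$. In that case every translate most visited in $[s,t]$ is also most visited in $[0,t]$, and so is not visited by time $n$. The terms with $t<2n$ add up to at most $1$. Hence
\begin{equation}\label{cut}
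O_{s,n}\le2O_n+1,\qquad s\le n/2.
\end{equation}
Decompose at the first visit to the translate and use (R), (\ref{hit}) and (\ref{qs}). For $N\le n\le4N$ this gives
\begin{equation}\label{old}
\E O_n\le\sum_y\PP(T_y\le n)\sum_{k\ge n}\frac{q_k}k\le\frac{CN}{g_N}\sum_{i\ge j}\frac{b_ig_{2^i}}{2^i}\le C\bar b_j,
\end{equation}
where $\bar b_j=\sum_{i\ge j}2^{(j-i)/2}b_i\ge b_j$.

Clearly $\sum_{j\le J}\bar b_j\le CJ$. By (\ref{abel}) we can fix $\Lambda$ so large that the $j\le J$ with $\bar b_j>\Lambda$ contribute at most $W_J/2$ to $W_J$, for every $J$. Call $j$ {\em good} if $\bar b_j\le\Lambda$ and $p_N\ge N^{-1/8}$. Then the good $j\le J$ contribute at least $W_J/2-C$.

\medskip\noindent{\bf The first moment.}
Let $j$ be good and large, and take $r=r_N/2$. By (\ref{dbl}), $U_N(r)\ge cNp_N\ge N^{3/4}$, and in particular $r\ge\rho$. Let $\Gamma_n$ be the event that exactly one translate is most visited at time $n$, that the time $m$ of the first visit to it satisfies $m\le n/2$ and is not isolated, and that $O_n\le\Lambda'$. By (R), (\ref{early}), (\ref{iso}) and (\ref{old}), we can choose $\delta$ and $\Lambda'$, independently of $j$, so that
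\[
\sum_{n\in{\cal N}}\PP(\Gamma_n)\ge c_0N/4.
\]
On $\Gamma_n$ there are more than $h$ times $s\le m$ with $|X_s-X_m|\le r$. For each of them, (R) and (\ref{cut}) give
\[
K_{s,n}\subseteq X_s+B(r_N),\qquad O_{s,n}\le2\Lambda'+1.
\]
For fixed $s\le n/2$ this event has probability at most $\PP(E_{n-s})$, where
\[
E_k=\{K_k\subseteq B(r_k),\ O_k\le2\Lambda'+1\}.
\]
Summing over $s$ and $n$, we get $c_0Nh/4\le N\sum_{k=N}^{4N}\PP(E_k)$. Thus $\sum_{k=N}^{4N}\PP(E_k)/k\ge cw_j$, and
\[
Z_J=\sum_{1\le k\le2^{J+2}}\frac{\one_{E_k}}k\qquad\mbox{satisfies}\qquad\E Z_J\ge cW_J-C.
\]

\medskip\noindent{\bf The second moment.}
On $E_k$, split $\sum_{t\ge k}\one_{E_t}/t$ into three parts. The terms with $t<2k$ add up to at most $2$. The terms with $t\ge2k$ for which a translate most visited at time $t$ is visited by time $k$ add up to at most $O_k\le2\Lambda'+1$. For the remaining terms, $E_t$ and (R) imply $K_{k,t}\cap B(r_t)\ne\emptyset$. For these we replace $E_k$ by $\{K_k\subseteq B(r_k)\}$ and use the Markov property at time $k$. Since $t/2\le t-k\le t$, two applications of (\ref{sum}) give
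\[
\E Z_J^2\le C\,\E Z_J+C(1+W_J)\sum_{k\le2^{J+2}}\frac{\PP(K_k\subseteq B(r_k))}k\le C\,\E Z_J+C(1+W_J)^2.
\]
As $W_J\to\infty$, the Paley--Zygmund inequality shows that $\PP(Z_J\ge cW_J)\ge c$ for all large $J$. So infinitely many $E_k$ occur with positive probability. \bsq

\section{Examples}\label{s4}

\pf{Theorem \ref{t2}}
By the local limit theorem for walks with finite variance \cite{Sp}, there is $r_0$ such that
\[
\PP(|X_k|\le r)\asymp\min(1,r^dk^{-d/2}),\qquad r\ge r_0,\ k\ge1.
\]
Sum over $k$, and use (\ref{dbl}) when $r<r_0$. For $1\le r\le\sqrt n$ we obtain
\[
U_n(r)\asymp r^2\log(e\sqrt n/r)\quad(d=2),\qquad\qquad U_n(r)\asymp r^2\quad(d\ge3).
\]
With $r_n=\psi_n\sqrt n$, the sequence $p_n$ is therefore comparable to $\psi_n^2\log(e/\psi_n)$ when $d=2$ and to $\psi_n^2$ when $d\ge3$. Both are nonincreasing, and the walk is transient when $d\ge3$. So Theorem \ref{t1} applies. \bsq

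\pf{Corollary \ref{cor}}
Take $\psi_n=a(\log n)^{-1/2}(\log\log n)^{-\gamma}$ for large $n$, with any $a>0$. When $d=2$ the terms of the series are of order $1/(n\log n\,(\log\log n)^{2\gamma-1})$. When $d\ge3$ they are of order $1/(n\log n\,(\log\log n)^{2\gamma})$. Convergence does not depend on $a$, so the lower limit is $0$ or $\infty$ as claimed. \bsq

\section{The connection with drifted walks}\label{s5}

In this section $X$ is the simple random walk and $A=\{0\}$. Put $\pi_n=\lambda_n^{d-2}e^{-\lambda_n^2/2}$, and note that $\pi_n\le C\pi_m$ for $m\le n$. We may assume that for large $n$,
\begin{equation}\label{red}
\log\log n\le\lambda_n^2\le3\log\log n.
\end{equation}
Indeed, if the lower bound fails infinitely often, then (\ref{test2}) diverges by monotonicity. It still diverges when $\lambda_n^2$ is replaced by $\lambda_n^2\vee\log\log n$, and this replacement strengthens the conclusion. Replacing $\lambda_n^2$ by $\lambda_n^2\wedge3\log\log n$ does not affect the convergence of (\ref{test2}). By the law of the iterated logarithm, it a.s.\ does not affect the events in the theorem either.

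For $N=2^j$ with $j$ large, put
\[
\sigma=\lfloor(N/\log j)^{1/2}\rfloor,\qquad\tau=\sigma^2,\qquad R=(N\log j)^{1/2}.
\]
We use the following classical estimates \cite{LL}. For $t\asymp N$, $|x|\le6R$ and $x$ of the same parity as $t$,
\begin{equation}\label{lclt}
\PP(X_t=x)\asymp t^{-d/2}e^{-d|x|^2/2t}.
\end{equation}
For all $t,x,y$ we have $\PP(X_t=x)\le Ct^{-d/2}e^{-c|x|^2/t}$ and $\PP(\max_{u\le t}|X_u|\ge y)\le Ce^{-cy^2/t}$.

For $|v|\le1$ let $\PP_v$ be the law of the nearest neighbor walk whose step $e$ has probability proportional to $e^{v\cdot e}$. On paths of length $t$, its density with respect to $\PP$ is $e^{v\cdot X_t}z^t$, where $z=1/\E e^{v\cdot X_1}$ and $1-z\asymp|v|^2$. Closed paths are less likely under $\PP_v$ than under $\PP$, so (\ref{crude}) holds under $\PP_v$ as well. So does (\ref{q1}), with $p=2$ and a constant independent of $v$.

\begin{lemma}\label{drift}
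Fix $\kappa\ge1$. There are numbers $\beta_j\ge1$ with $\sum_{j\le J}\beta_j\le CJ$ such that
\[
\E_v(M_{4N}-M_{N/4})\le\beta_jg_\tau\qquad\mbox{whenever }\kappa^{-1}\le\sigma|v|\le\kappa.
\]
\end{lemma}

\pf{Lemma \ref{drift}}
For $\ell\ge2$ let $H_\ell=\min\{n:M_n=\ell\}$ and $m(\ell)=\E_vH_\ell$. The variables $M_{kn,(k+1)n}$, $k\ge0$, are i.i.d., so
\begin{equation}\label{trial}
m(\ell)\le n/\PP_v(H_\ell\le n),\qquad n\ge1.
\end{equation}
Write $\phi(x)=\min(x,1/x)$. By (\ref{trial}) and Markov's inequality,
\begin{equation}\label{phi}
\E_v(M_{4N}-M_{N/4})=\sum_\ell\PP_v(N/4<H_\ell\le4N),
\end{equation}
and the $\ell$th term is at most $C\phi(N/m(\ell))$. We need two more facts.

The first is that for $n\le C\tau$,
\begin{equation}\label{comp}
\PP_v(M_n\ge\ell)\asymp\PP(M_n\ge\ell),
\end{equation}
uniformly in $\ell$. To see this, let $D$ be the event that some site of $B(\sqrt n)$ is visited $\ell$ times by time $n$. Restart the walk each time it has moved a distance greater than $\sqrt n$. Under either law the mean number of restarts by time $n$ is bounded, so the probability of $\{M_n\ge\ell\}$ is comparable to that of $D$. The event $D$ occurs at a stopping time, at most $n$, at which the walk is in $B(\sqrt n)$. The density of $\PP_v$ at that time lies between two positive constants. This proves (\ref{comp}).

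For the second fact, let $y=X_{H_\ell}$. The path up to $H_\ell$ consists of an initial piece ending at $T_y$, followed by excursions $\gamma_1,\ldots,\gamma_{\ell-1}$ from $y$, which we translate to the origin. Replace $\gamma_i$ by the two-step excursion with the same first step. The count at $y$ is unchanged and no other count increases, so the new path also first reaches level $\ell$ at its last step. Such paths have total probability $1$. Hence $\PP_v(\gamma_i=\gamma)\le C\PP_v(\gamma)$, where $\PP_v(\gamma)$ is the probability that the walk begins with the excursion $\gamma$. For any $F\ge0$,
\begin{equation}\label{exc}
\E_v\sum_{i<\ell}F(\gamma_i)\le C\ell\sum_\gamma F(\gamma)\PP_v(\gamma).
\end{equation}

\medskip\noindent{\em The case $d\ge2$.}
Here $g_\tau\asymp g_N$. By (\ref{crude}), the levels $\ell>Cg_N\log N$ contribute $O(1)$ to (\ref{phi}), so we consider only the other levels. Let $G(z)=\sum_k\PP(X_k=0)z^k$. The first return time has generating function $1-1/G$. Taking $F$ to be the length in (\ref{exc}),
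\[
\E_v(H_\ell-T_y)\le C\ell\,G'(z)/G(z)^2\le C\tau.
\]
Indeed, for $d=2$ we have $G'(z)\le C\tau$ and $G(z)^2\ge c(\log N)^2\ge c\ell$. For $d\ge3$ we have $G'(z)\le C\sqrt\tau$ and $\ell\le C\log N$.

Fix an integer $C_1$ such that $\PP_v(H_\ell-T_y>C_1\tau)\le1/4$. With probability at least $1/4$, both $H_\ell\le2m(\ell)$ and $H_\ell-T_y\le C_1\tau$. Then some site is visited $\ell$ times in one of the intervals $[kC_1\tau,(k+2)C_1\tau]$, $0\le k\le2m(\ell)/C_1\tau$. Therefore
\[
\frac14\le\Big(\frac{2m(\ell)}{C_1\tau}+1\Big)\PP_v(M_{2C_1\tau}\ge\ell).
\]
Define
\[
m_j^*(\ell)=\min_{1\le n\le2C_1\tau}\frac n{\PP(M_n\ge\ell)},
\]
which does not depend on $v$. By (\ref{trial}), (\ref{comp}) and the preceding bound,
\[
c\,m(\ell)\le m_j^*(\ell)\le C(m(\ell)+\tau).
\]
Since $\tau\le N$, it follows that $\phi(N/m(\ell))\le C\phi(N/m_j^*(\ell))$. So the lemma's inequality holds with
\[
\beta_j=C+\frac C{g_N}\sum_{2\le\ell\le Cg_N\log N}\phi\big(2^j/m_j^*(\ell)\big).
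\]
For fixed $\ell$, $m^*_j(\ell)$ is nonincreasing in $j$. Thus $2^j/m_j^*(\ell)$ at least doubles with each step in $j$, and $\sum_j\phi(2^j/m_j^*(\ell))\le C$. This gives $\sum_{J/2<j\le J}\beta_j\le CJ$, as required.

\medskip\noindent{\em The case $d=1$.}
Here $g_\tau\asymp\sigma$, and we may take $v>0$. It suffices to show that for some integer $C_2$,
\begin{equation}\label{grow}
m(\ell+C_2\sigma+1)\ge\tfrac98\,m(\ell),\qquad\ell\ge2,
\end{equation}
since then $\sum_\ell\phi(N/m(\ell))\le C\sigma$.

Let $I$ be an interval of $\sigma$ sites. We claim that, from any starting point and under $\PP_v$ or $\PP_{-v}$,
\begin{equation}\label{slab}
\mbox{the mean of }\max_{x\in I}\mu_\infty(\{x\})\mbox{ is at most $C\sigma$ times the probability of hitting }I.
\end{equation}
Indeed, $\E_{\pm v}M_\tau\le C\sigma$ by (\ref{comp}) and the classical bound $\E M_\tau\le C\sqrt\tau$ \cite{Rev}. Moreover, with probability at least $c$, the walk has left $I$ forever $\tau$ steps after hitting it.

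For $i\in Z$ let $I_i=y+[i\sigma,(i+1)\sigma)$. Let $S_i$ be the maximal local time in $I_i$ of the excursions $\gamma_1,\ldots,\gamma_{\ell-1}$ taken together, in their original position. Let $S_i'$ be the maximal local time in $I_i$ of the walk after time $H_\ell$. By (\ref{slab}) and the gambler's ruin formula, $\E_v(S_i'\mid{\cal F}_{H_\ell})$ is at most $C\sigma$ for all $i$, and at most $C\sigma e^{-c|i|}$ for $i<0$. Here ${\cal F}_n$ is the natural filtration.

An excursion has the same probability under $\PP_v$ and $\PP_{-v}$. Under $\PP_{-v}$, the chance of reaching $i\sigma$ before returning to $0$ is at most $C\sigma^{-1}e^{-ci}$ for $i\ge1$. So (\ref{exc}) and (\ref{slab}) give
\[
\PP_v(S_i>0)\le C\ell\sigma^{-1}e^{-ci},\qquad\E_vS_i\le C\ell e^{-ci},\qquad i\ge1.
\]
For $i_0\ge1$ we deduce that
\begin{align*}
\PP_v\big(\max_{i\le i_0}S_i'>C_2\sigma\big)&\le Ci_0/C_2,\\
\sum_{i>i_0}\Big(\PP_v(S_i>\ell/2)+\PP_v(S_i>0,\ S_i'>\ell/2)\Big)&\le Ce^{-ci_0}.
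\end{align*}
The initial piece can visit an $I_i$ with $i>i_0$ only if $y<0$. The walk must then either go below $-i_0\sigma/2$ or return to $0$ from above $i_0\sigma/2$. This has probability at most $2e^{-ci_0}$.

Choose $i_0$ and then $C_2$ so large that all these events together have probability at most $1/4$. Outside them, no site visited by time $H_\ell$ ever receives more than $\ell+C_2\sigma$ visits. Then $H_{\ell+C_2\sigma+1}\ge H_\ell+H'_\ell$, where $H'_\ell$ is defined for the walk restarted at $H_\ell$. By (\ref{trial}), $H_\ell'>m(\ell)/2$ with probability at least $1/2$. So $H_{\ell+C_2\sigma+1}-H_\ell\ge m(\ell)/2$ with probability at least $1/4$, which proves (\ref{grow}). \bsq

\begin{lemma}\label{up}
For $N\le s\le2N$, with $\beta_j$ as in Lemma \ref{drift} for a suitable $\kappa$,
\[
\PP\big(X_t\in K_t\mbox{ and }a_s-\sigma\le|X_t|\le5R\mbox{ for some $t$ with }|t-s|\le3\tau\big)\le C\beta_j\frac\tau N\pi_N.
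\]
\end{lemma}

\pf{Lemma \ref{up}}
We first show that for $N/2\le t\le3N$ and $cR\le|x|\le6R$,
\begin{equation}\label{ball}
\PP(X_t\in K_t,\ X_t=x)\le C\beta_j\frac{g_\tau}N\,\PP(X_t=x).
\end{equation}
Reversing the order of the steps, the left side equals $\PP(0\in K_t,\ X_t=x)$. Fix a small $\epsilon>0$, and let $k$ be the time of the last visit to $0$ before $t$. Note that $0\in K_u$ for all $u\in[k,t]$.

Consider first $k\ge(1-\epsilon)t$. By (\ref{q2}), $q'_k\le Cjg_NN^{-1-d/2}$. The probability of going from $0$ to $x$ in $i$ steps without returning to $0$ is $\PP(T_x=i)$. By (\ref{hit}) and the Gaussian upper bound, this range of $k$ contributes at most
\[
Cjg_NN^{-1-d/2}\,\PP(T_x\le\epsilon t)\le C_\epsilon N^{-d}j^{1-c/\epsilon}.
\]
By (\ref{lclt}), the right side of (\ref{ball}) is at least $cN^{-d}j^{-C}$. So this contribution is negligible once $\epsilon$ is small enough.

For $k<(1-\epsilon)t$ take $v=dx/t$, so that $\sigma|v|\asymp1$. Conditionally on $X_t=x$, the laws $\PP$ and $\PP_v$ agree. Also $\PP_v(X_t=x)\ge cN^{-d/2}$ by (\ref{lclt}), while $\sup_y\PP_v(X_u=y)\le Cu^{-d/2}$ for all $u$. The Markov property at any time $u\in[(1-\epsilon)t,(1-\epsilon/2)t]$ gives
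\[
\PP\big(0\in K_t,\ k<(1-\epsilon)t\mid X_t=x\big)\le C\,\PP_v(0\in K_u).
\]
Average over $u$ and apply (\ref{q1}) and Lemma \ref{drift}. This proves (\ref{ball}).

Now apply (I) with $h=\tau$ at the first time $t$ described in the lemma. The probability to be estimated is at most
\[
\frac C{g_\tau}\sum_{|t-s|\le4\tau}\PP\big(X_t\in K_t,\ a_s-C\sigma\le|X_t|\le6R\big).
\]
For these $t$ we have $d(a_s-C\sigma)^2/t\ge\lambda_s^2-C$, by (\ref{red}). So (\ref{lclt}) gives
\[
\PP(a_s-C\sigma\le|X_t|\le6R)\le C\pi_s\le C\pi_N,
\]
and the lemma follows from (\ref{ball}). \bsq

By a {\em window} we mean an interval of integers $W=(s',s]\subset[N,2N]$ with $\tau\le s-s'\le2\tau$. Let ${\cal G}(W)$ be the event that for some $t\in W$,
\begin{equation}\label{G}
K_t=\{X_t\},\qquad a_s<|X_t|\le a_s+5\sigma,\qquad\max_{u\le t}|X_u|\le\sqrt N\log N.
\end{equation}

\begin{lemma}\label{low}
For large $j$ and every window $W$, $\PP({\cal G}(W))\ge c(\tau/N)\pi_{2N}$.
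\end{lemma}

\pf{Lemma \ref{low}}
Let $\zeta_t$ be the first $u\ge1$ such that $|X_{t+u}-X_t|\ge\sigma$ or $u=\lfloor\tau/4\rfloor$. Let $D_t$ be the event that $a_s<|X_t|\le a_s+5\sigma$, that $K_{t+\zeta_t}=\{X_t\}$, and that $X_t$ is not visited during $(t,t+\zeta_t]$. On $D_t$ we have $K_t=\{X_t\}$.

Fix $t\in(s-\tau/2,s-4]$ and $x$ with $a_s+2\sigma\le|x|\le a_s+3\sigma$. Given $X_t=x$, the steps are exchangeable, and $(X_u-ux/t)/(t-u)$ is a martingale. Doob's inequality on $[0,t/2]$ and time reversal show that $\max_{u\le t}|X_u-ux/t|^2$ has conditional mean at most $Ct$. Since $|x|^2/t\to\infty$, with conditional probability at least $1/2$ we have $|X_u-ux/t|\le|x|/10$ for all $u\le t$.

Extend the steps of such a path periodically in both directions. In the extended path, two visits to one site are at most $t/5$ steps apart. Its local time is periodic, so it attains a maximum. Rotate the $t$ steps cyclically so that the rotated path ends at the last visit to a maximizing site. The rotated path then has the following property: if its first $\zeta_0$ steps are moved to the end, the site occupied at time $t-\zeta_0$ is most visited and is not visited again. Since rotations preserve probabilities, the paths with this property that end at $x$ have total probability at least $\PP(X_t=x)/2t$.

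Given such a path, move its first $\zeta_0$ steps to the end, and insert the steps $e_1,-e_1,-e_1,e_1$ at time $t-\zeta_0$. This makes the favorite site unique. The new path realizes $D_{t'}$ with $t'=t-\zeta_0+4\in W$, because its position at time $t'$ is within $\sigma+1$ of $x$. It has length $t'+\zeta_{t'}$, and together with $t'$ it determines $t$, $x$ and the old path. Hence, by (\ref{lclt}),
\begin{equation}\label{Dt}
\sum_{t'\in W}\PP(D_{t'})\ge\frac cN\sum_{s-\tau/2<t\le s-4}\PP(a_s+2\sigma\le|X_t|\le a_s+3\sigma)\ge c\frac\tau N\pi_s.
\end{equation}

Let $\theta$ be the first time in $W$ at which the first two conditions of (\ref{G}) hold. If $D_t$ and $D_{t'}$ both occur with $t<t'$, then $t'>t+\zeta_t$, since $X_t$ remains the unique favorite until time $t+\zeta_t$. So the intervals $[t,t+\zeta_t]$, for those $t\in W$ such that $D_t$ occurs, are disjoint and lie in $[\theta,\theta+3\tau]$. Each either has length $\lfloor\tau/4\rfloor$ or carries a displacement of at least $\sigma$. Their number is therefore at most $C$ plus the number of successive displacements of size $\sigma/2$ during $[\theta,\theta+3\tau]$. Given ${\cal F}_\theta$, this has bounded mean.

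It follows from (\ref{Dt}) that $\theta$ exists with probability at least $c(\tau/N)\pi_{2N}$. This is at least $cj^{-2}$ by (\ref{red}), whereas the last condition of (\ref{G}) fails with probability at most $Ce^{-cj^2}$. \bsq

\pf{Theorem \ref{t3}}
Put $\Pi_J=\sum_{j\le J}\pi_{2^j}$. The series (\ref{test2}) converges if and only if $\Pi_J$ is bounded. By (\ref{abel}), $\sum_{j\le J}\beta_j\pi_{2^j}\le C\Pi_J$.

Suppose that the series converges. If $K_n\not\subseteq B(a_n)$ infinitely often, then by considering last visits and using (R), we find infinitely many $t$ with $X_t\in K_t$ and $|X_t|>a_t$. By the law of the iterated logarithm, $|X_t|\le5R$ for all large $t\in[N,2N]$. Cover $[N,2N]$ by $CN/\tau$ intervals of length $\tau$, and apply Lemma \ref{up} with $s$ the left endpoint of each. The probabilities add up to at most $C\sum_j\beta_j\pi_{2^j}<\infty$, and Borel--Cantelli gives the first assertion.

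Suppose that the series diverges. Partition the blocks $(2^j,2^{j+1}]$, $j_0\le j\le J$, into windows $W_1,W_2,\ldots$, listed in increasing order, with right endpoints $s_i$. Let $Z=\sum_i\one_{{\cal G}(W_i)}$. By Lemma \ref{low}, $\E Z\ge c\Pi_J-C$.

Let $W_i\subset[N,2N]$, and let $\theta$ be the first time in $W_i$ at which (\ref{G}) holds. On ${\cal G}(W_i)$ we bound $\PP({\cal G}(W_{i'})\mid{\cal F}_\theta)$ for $i'>i$. The later event requires the walk to move a distance at least
\[
a_{s_{i'}}-a_{s_i}-5\sigma\ge\lambda_N(\sqrt{s_{i'}}-\sqrt{s_i})/\sqrt d-5\sigma
\]
within $s_{i'}-s_i+2\tau$ steps after $\theta$. We distinguish three ranges.

If $s_{i'}\le4N$, the distance is at least $(c(i'-i)-5)\sigma$ and the time is at most $C(i'-i)\tau$. The probability is at most $Ce^{-c(i'-i)}$.

If $4N<s_{i'}\le N(\log N)^{10}$, the probability is at most $Ce^{-c\lambda_N^2}\le Cj^{-c}$. There are at most $C(\log j)^2$ such windows.

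If $s_{i'}>N(\log N)^{10}$, let $N'=2^{j'}$, $\sigma'$ and $\tau'$ be the parameters of $W_{i'}$. Then $\theta\le\tau'$ and $\max_{u\le\theta}|X_u|\le\sigma'$. So the favorite site in ${\cal G}(W_{i'})$ is not visited by time $\theta$. By (R), the walk restarted at $\theta$ realizes the event of Lemma \ref{up} with $s=s_{i'}$. The probability is at most $C\beta_{j'}(\tau'/N')\pi_{N'}$.

Summing over $i'$ gives $\E Z^2\le C(1+\Pi_J)\E Z$. By the Paley--Zygmund inequality, $\PP(Z\ge c\Pi_J)\ge c$ for all large $J$. Hence, with positive probability, $K_t\cap B(a_t)=\emptyset$ infinitely often.

Finally, a.s.\ $K_n$ eventually avoids any given finite set. This follows from Lemma \ref{loc} when $d\ge2$, and it is the theorem of Bass and Griffin \cite{BG} when $d=1$. As in Section \ref{s3}, the Hewitt--Savage law shows that the probability is $1$. \bsq

\end{document}
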